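\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\spec}{spec}

\title[The Kadison--Kaplansky conjecture in $GL_3$]{The Kadison--Kaplansky conjecture for subgroups of $GL_3$ over global fields without complex places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a global field with no complex place, for example $\QQ$, and let $\Gamma$ be any subgroup of $GL_3(F)$. We show that the canonical trace takes the same values on $K_0(C^*_r\Gamma)$ as on the index classes of equivariant Dirac operators. If $\Gamma$ is torsion-free, $C^*_r\Gamma$ therefore has no idempotents other than $0$ and $1$, as conjectured by Kadison and Kaplansky. We assume neither discreteness, cocompactness nor rapid decay. The result follows from a local theorem: if $k$ is $\RR$ or a non-archimedean local field, then the $\gamma$-element of $PGL_3(k)$ preserves the trace on $K_0(B\rtimes_r\Gamma)$, for every countable $\Gamma\subset GL_3(k)$ and every coefficient algebra $B$ with an invariant trace.
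\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine the range of the trace on the $K$-theory of reduced crossed products, for a class of linear groups in which the rapid decay property (RD) fails. We work with the following data:
\begin{itemize}
\item a countable group $\Gamma$;
\item a separable unital $\Gamma$-$C^*$-algebra $B$ with an invariant tracial state $\tau_B$, the main example being $B=\CC$.
\end{itemize}
They define a trace $\tau(\sum b_gU_g)=\tau_B(b_1)$ on $B\rtimes_r\Gamma$, and hence a homomorphism $\tau:K_0(B\rtimes_r\Gamma)\to\RR$.

Let $B=\CC$, and let $D$ be an equivariant Dirac operator on an even-dimensional proper cocompact $\Gamma$-manifold $M$ with cut-off function $\chi_M$. The $L^2$-index theorem of Wang \cite{Wang} states that
\begin{equation}\label{L2}
\tau(\Ind D)=\int_M\chi_M\,{\rm AS}(M),
\end{equation}
where ${\rm AS}(M)$ is the Atiyah--Singer integrand. Following Connes and Moscovici \cite{CM}, Piazza and Posthuma \cite{PP} extended this formula to higher cocycles for proper actions of Lie groups, using property RD to pair the cocycles with $K$-theory.

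Such formulae describe the pairing on index classes. The remaining question is what it does on the rest of $K$-theory. The Baum--Connes conjecture predicts that there is no rest: the assembly map $\mu:K_0^{\rm top}(\Gamma;B)\to K_0(B\rtimes_r\Gamma)$ should be onto. For higher rank lattices, the published proofs of surjectivity again use RD. That property fails for $SL_3(\ZZ)$, $SL_3(\ZZ[1/p])$ and $SL_3(\mathbb F_q[t])$. We answer the question for the trace.

\begin{theorem}\label{main}
Let $F$ be a totally real number field or a global function field, and let $\Gamma$ be a subgroup of $GL_3(F)$. Then:
\begin{itemize}
\item[$(i)$] $\tau\big(K_0(B\rtimes_r\Gamma)\big)=\tau\big(\mu(K_0^{\rm top}(\Gamma;B))\big)$ for every $B$ as above;
\item[$(ii)$] $\tau(K_0(C^*_r\Gamma))$ lies in the subring of $\QQ$ generated by the inverses of the orders of the finite subgroups of $\Gamma$;
\item[$(iii)$] if $\Gamma$ is torsion-free, then $\tau(K_0(C^*_r\Gamma))=\ZZ$ and the only idempotents of $C^*_r\Gamma$ are $0$ and $1$.
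\end{itemize}
\end{theorem}

In particular the Kadison--Kaplansky conjecture holds for every torsion-free subgroup of $GL_3(\QQ)$. We obtain Theorem \ref{main} by applying the next result at one place of $F$ after another.

\begin{theorem}\label{local}
Let $k$ be $\RR$ or a non-archimedean local field, and let $\Gamma$ be a countable subgroup of $GL_3(k)$, not necessarily discrete. Let $\gamma$ be the $\gamma$-element of $PGL_3(k)$. Then
\[
\tau(\gamma x)=\tau(x)\qquad\text{for all }x\in K_0(B\rtimes_r\Gamma).
\]
\end{theorem}

The real and the non-archimedean proofs use different geometry, but follow the same steps:
\begin{enumerate}
\item We construct difference classes $\beta:K_0(B\rtimes_r\Gamma)\to K_0(A)$ with $\beta\gamma=\beta$. Over $\RR$ they come from line bundles on the space of conformal structures on $S^2$. Otherwise they come from a matching of the cells of the building, which is equivariant away from a tree.
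\item We choose a cyclic cocycle on a dense subalgebra of $A$. It is a transverse fundamental class over $\RR$, and a finite-part trace otherwise.
\item We show that on the algebraic crossed product the cocycle gives back $\tau$ exactly, with no coboundary term. Over $\RR$ this needs a combination of three line bundles.
\item We extend the cocycle to a holomorphically closed subalgebra. This subalgebra contains a holomorphic family of invertibles, built from resolvents, which represents $\beta x$. Lemmas \ref{key} and \ref{count} take the place of RD here.
\item We continue the identity of step (3) analytically from $\infty$ into the spectral gap. This shows that $\tau$ factors through $\beta$.
\end{enumerate}

The Kadison--Kaplansky conjecture was proved for free groups by Pimsner and Voiculescu \cite{PV}, and for hyperbolic groups by Puschnigg \cite{Pu1}. Through the Baum--Connes conjecture it is known for groups with the Haagerup property \cite{HK}, and so for all torsion-free subgroups of $GL_2$ over any field \cite{GHW}. In degree three, Lafforgue \cite{La1,La2} treated cocompact lattices, using RD (see also \cite{RRS}). Surjectivity of $\mu$ for $SL_3(\ZZ)$ is listed as open in \cite{Va}. The usual methods meet two obstructions in higher rank: strong property (T) \cite{La3}, and the lack of finitely summable Fredholm modules \cite{Pu2}. Some hypothesis on $\Gamma$ is needed in Theorem \ref{main}, since counterexamples to the general conjectures have recently been announced \cite{OAI,Yu}.

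Several ingredients have earlier sources. The use of a bundle of metrics, and of derivations to control a triangular action, is due to Connes \cite{C2}. Fuchs \cite{Fu} lifted the trace to a boundary crossed product in order to study idempotents in group rings of cocompact lattices in $SL_n(\CC)$. Our matching is a rank two version of the Julg--Valette operator \cite{JV}, and we use it as Connes does for free groups \cite{C1}. The finite-part trace is a discrete relative of the canonical trace of Kontsevich and Vishik \cite{KV}.

We do not prove that $\mu$ is surjective. Our arguments also do not cover complex places, or $GL_n$ for $n\ge4$.

\section{Preliminaries: the $\gamma$-element and the geometry at infinity}

Until Section \ref{appl}, $k$ and $\Gamma$ are as in Theorem \ref{local}, and $\Gamma$ acts through $G=PGL_3(k)$. We write $X$ for the symmetric space or the building of $G$.

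\subsection{Crossed products and the $\gamma$-element}
For a $\Gamma$-$C^*$-algebra $D$ put $D_\Gamma=(B\otimes D)\rtimes_r\Gamma$. Elements of $KK^\Gamma$ act on the groups $K_*(D_\Gamma)$ by descent. When convenient we replace $B$ by a matrix algebra over $B$, with the unnormalized trace. We put $\|b\|_2=\tau_B(b^*b)^{1/2}$.

The idempotent $\gamma\in KK^G(\CC,\CC)$ is constructed in \cite{Ka,KS}. We use two standard facts about it; see \cite{Ka,KS,HK,Tu}.
\begin{itemize}
\item[$(\gamma1)$] The restriction of $\gamma$ to a closed amenable subgroup $H$ is $1$. Hence $\gamma$ acts as the identity on every $G$-algebra induced from $H$. It also acts as the identity on every proper $G$-algebra.
\item[$(\gamma2)$] If $\Gamma$ is discrete in a finite product $\prod GL_3(k_i)$, then the product of the corresponding elements $\gamma_i$ is the $\gamma$-element of $\Gamma$. Its range in $K_*(B\rtimes_r\Gamma)$ is the range of $\mu$.
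\end{itemize}
In $(\gamma2)$ the centres of the factors contribute nothing, because they are amenable.

\begin{lemma}\label{boundary}
Let $k$ be non-archimedean and let $\overline X$ be the visual compactification of $X$. Then $\gamma$ acts as the identity on $K_*(C(\overline X)_\Gamma)$.
\end{lemma}

\begin{proof}
Call a separable nuclear $G$-algebra $D$ good if the idempotent $1-\gamma$ vanishes on $K_*(D_\Gamma)$. This property passes to $KK^G$-retracts. It passes to extensions, because linear groups are exact \cite{GHW}.

The algebra $C_0(X)$ is good by $(\gamma1)$. The boundary is the union of a closed set $G/Q_1\sqcup G/Q_2$ and an open set $G/Q_0\times(0,1)$. Here $Q_0$ is a minimal parabolic subgroup, which is amenable, and $Q_1,Q_2$ are maximal parabolic subgroups.

For $i=1,2$, the group $Q_i$ acts on the tree of its Levi factor with amenable stabilizers. By \cite{JV}, $\CC$ is a $KK^{Q_i}$-retract of the Kasparov--Skandalis algebra of the subdivided tree. That algebra is an extension of algebras induced from vertex and edge stabilizers. Inducing to $G$ and using $(\gamma1)$, we see that $C(G/Q_i)$ is good. Hence so is $C(\overline X)$.
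\end{proof}

\subsection{Conformal structures on the sphere}
Let $k=\RR$, and identify $G$ with $SL_3(\RR)$. It acts on the unit sphere $Y=S^2$ by $\xi\mapsto g\xi/|g\xi|$. Put $\ell(g)=\log(\|g\|\,\|g^{-1}\|)$.

Let $Z\to Y$ be the bundle of conformal structures on the tangent planes. Beltrami coefficients identify $Z$ with the open unit disc bundle of a Hermitian line bundle $V_0$ of Euler number $\pm4$. The group $G$ acts smoothly on the closed disc bundle $\overline Z$, by M\"obius maps between the fibres, and preserves its orientation. It is transitive on $Z$, with solvable stabilizers.

Give the fibres curvature $-1$, and let $t$ be the distance to the origin of the fibre. Then $e^t$ is the dilatation with respect to the round metric. Put
\[
w=1-|z|^2,\qquad w_g=g_*w.
\]
We have $e^{-t}\le w\le4e^{-t}$. For each $g$, the ratio $w_g/w$ is bounded above and below by positive constants.

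Let $P\to Z$ be the circle bundle whose fibre at $z$ consists of the oriented bases of the tangent plane of $Y$ that are conformal for $z$ and have round area one. The group $G$ acts on $P$. A point of $P$ determines a coframe $\varepsilon^1,\varepsilon^2,\eta^1,\eta^2$ of $Z$, as follows. The $\eta^i$ are dual to the given basis. The $\varepsilon^i$ are the associated orthonormal coframe of the fibre, extended by zero on the Levi-Civita horizontal spaces.

Forms generated by the $\eta^i$ are called \emph{horizontal}. The action of $g$ multiplies $\eta^1$ and $\eta^2$ by one positive function, and
\[
g_*\varepsilon^i=\varepsilon^i+n^i_g
\]
with $n_g^i$ a horizontal $1$-form. Let $dm$ be the measure on $P$ given by $\varepsilon^1\varepsilon^2\eta^1\eta^2$ and normalized arc length. For $\nu=\nu_1\eta^1+\nu_2\eta^2$ put $|\nu|^2=|\nu_1|^2+|\nu_2|^2$. The density $|\nu|^2dm$ transforms naturally under $G$, because $Y$ has dimension two. A covector on $Y$ of round length one has $|\nu|\le e^{t/2}$.

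\begin{lemma}\label{key}
The integral $\int w_g^2\,dm$ is finite and independent of $g$. Moreover $|n^i_g|\le C_g\,w^{-1/2}$, and
\[
\int (w^2w_g+w\,w_g^2)\,|n^i_g|^2\,dm\le C(1+\ell(g))^2 .
\]
\end{lemma}

\begin{proof}
On each fibre $w_g$ is a translate of $w$, and $e^{-2t}$ is integrable on the hyperbolic plane. This gives the first claim.

The round metric and its image under $g$ have the same unparametrized geodesics. Their Levi-Civita connections therefore differ by the tensor $\omega(u)v+\omega(v)u$, for a $1$-form $\omega$. Comparing volume forms gives $\omega=-d\log|g^{-1}\xi|$. The forms $n_g^i$ measure the difference of the two horizontal lifts, so
\[
|n_g^i|\le Ce^{t/2}|\omega|_{\rm round}.
\]
This proves the second claim.

We have $n^i_{g^{-1}}=-g^{-1}_*n^i_g$, so replacing $g$ by $g^{-1}$ exchanges the two terms of the integral. We estimate the first one. Let $\Delta(\xi)$ be the distance between the two conformal structures at $\xi$. In Fermi coordinates along the geodesic through points $a,b$ at distance $\Delta$,
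\[
\int_{\mathbb H^2}e^{-d(z,a)-d(z,b)}\le\int\frac{dr}{\cosh r}\int\frac{ds}{\cosh s\,\cosh(s-\Delta)}\le C(1+\Delta)e^{-\Delta}.
\]
Since $\Delta\le\ell(g)$, it remains to prove that
\begin{equation}\label{sphere}
\int_Y|\omega|_{\rm round}^2\,e^{-\Delta}\le C(1+\ell(g)).
\end{equation}

After a rotation, $Q(\xi)=|g^{-1}\xi|^2=\sum a_i\xi_i^2$ with $a_1a_2a_3=1$. Then $|\omega|^2_{\rm round}\le\sum a_i/Q$. On covectors $\zeta\perp\xi$, the transported metric is proportional to $\sum\zeta_i^2/a_i$. The restriction of this form to $\xi^\perp$ has determinant $Q$ and trace $S=\sum(1-\xi_i^2)/a_i$. Hence $e^\Delta\ge S/(2\sqrt Q)$, and
\[
|\omega|^2_{\rm round}\,e^{-\Delta}\le2\sum_i\frac{a_i}{S\sqrt Q}.
\]
For the term $i=1$, write $\xi=(s,\sqrt{1-s^2}\cos\phi,\sqrt{1-s^2}\sin\phi)$. The area element is $ds\,d\phi$. We have $Q\ge\max(a_1s^2,a_{\min})$ and $S\ge\sin^2\phi/a_2+\cos^2\phi/a_3$. Therefore
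\[
\int_Y\frac{a_1}{S\sqrt Q}\le2\sqrt{a_1}\,(1+\ell(g))\cdot2\pi\sqrt{a_2a_3}=4\pi(1+\ell(g)).
\]
The other two terms are treated in the same way, which proves \eqref{sphere}.
\end{proof}

\subsection{Walls in the building}\label{walls}
Let $k$ be non-archimedean, with ring of integers $O$, uniformizer $\pi$ and residue field of order $q$. The vertices of $X$ are homothety classes of lattices in $k^3$, and its cells are periodic chains of lattices. We write $d$ for the graph distance. We fix a vertex $x$ and put $\ell(g)=d(x,gx)$.

Given a vertex $y=[L]$, there are a basis $e_1,e_2,e_3$ of $L$ and a representative $\Lambda$ of $x$ such that
\begin{equation}\label{basis}
\Lambda=\pi^{-1}\langle e_1,\pi^re_2,\pi^{r+n}e_3\rangle,\qquad r,n\ge0 .
\end{equation}
The vertices with $r=r_x(y)=0$ form the \emph{wall} of $x$. We call $n=n_x(y)$ the \emph{level} of $y$. Both numbers change by a bounded amount when $x$ or $y$ moves along an edge.

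The \emph{residue space} of $y$ is $\pi^{-1}L/L$. For a subspace $S$ of it, $L_S$ denotes the preimage of $S$ in $\pi^{-1}L$. The \emph{reduction} at $y$ of a subspace $E\subset k^3$ is the image of $E\cap\pi^{-1}L$.

Let $\bar x(y)$ be the image of $\Lambda$ in the residue space. It is a line if $r>0$, and a plane if $r=0<n$. For $n>0$, let $\Pi_x(y)$ be the image of $\pi^{-r}\Lambda\cap\pi^{-1}L$. This is a plane containing $\bar x(y)$, namely the reduction of $ke_1+ke_2$. These subspaces are stable in the following sense.

\begin{itemize}
\item[(S)] Let $x',y'$ be within distance $c$ of $x,y$. If $r_x(y)>2c$, then $\bar x'(y')$ is the reduction of $ke_1$. If $n_x(y)>4c$, then $\Pi_{x'}(y')$ is defined and is the reduction of $ke_1+ke_2$.
\end{itemize}

Indeed, $\bar x'(y')$ is spanned by the reductions of the longest vectors of a lattice representing $x'$, for a norm representing $y'$. If $r>2c$, each such vector is a multiple of $e_1$ plus a strictly shorter vector. The second statement is the same argument in $\bigwedge^2k^3$.

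\smallskip
\emph{Blocks.} For a plane $\Pi$ in the residue space of $y$, the \emph{block} $C(y,\Pi)$ consists of the cells
\[
\{y\},\quad\{y,[L_\Pi]\},\quad\{y,[L_S]\},\quad\{y,[L_S],[L_\Pi]\}\qquad(S\subset\Pi\text{ a line}).
\]
Fix a plane $E\subset k^3$, and take $\Pi$ to be its reduction at each vertex. The resulting blocks partition the cells of $X$. To see this, note that the image in $k^3/E$ of a periodic chain jumps once per period. The chain lies in the block of $[L]$ exactly when $L$ is the first lattice after a jump.

Put $C_x(y)=C(y,\Pi_x(y))$. By (S) there is $n_0\ge2$ such that the blocks $C_x(y)$ with $n_x(y)\ge n_0$ are pairwise disjoint, and cover all cells of sufficiently high level.

\smallskip
\emph{Parents.} Let $n_x(y)\ge2$ and $\Pi=\Pi_x(y)$. The \emph{parent} of $y$ is
\[
y^-=[L_\Pi]=[\langle\pi^{-1}e_1,\pi^{-1}e_2,e_3\rangle].
\]
It has the same $r$ as $y$, and level $n-1$. The line $S_y=\pi^{-1}L/L_\Pi$ in the residue space of $y^-$ is not contained in $\Pi_x(y^-)$.

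Conversely, each of the $q^2$ lines outside $\Pi_x(y^-)$ is $S_y$ for exactly one child $y$. This follows from \eqref{basis} at $y^-$, because that normal form is unchanged when an $O$-linear combination of $e_1,e_2$ is added to $e_3$.

Multiplication by $\pi^{-1}$ identifies $\Pi$ with the residue space of $y^-$ modulo $S_y$, and hence with $\Pi_x(y^-)$. This identification takes $\bar x(y)$ to $\bar x(y^-)$, and gives a bijection $C_x(y)\cong C_x(y^-)$. It depends only on the triple $(y^-,\Pi_x(y^-),S_y)$.

\begin{lemma}\label{count}
For each $R$ there is $C$ with the following property. For all vertices $x,x'$, at most $C(1+d(x,x'))$ vertices $y$ satisfy $r_x(y),r_{x'}(y)\le R$, $\ n_x(y),n_{x'}(y)>0$ and $\Pi_x(y)\ne\Pi_{x'}(y)$.
\end{lemma}

\begin{proof}
Choose representatives $\Lambda,\Lambda'$ as in \eqref{basis}, with corresponding planes $E,E'\subset k^3$. Then $\Lambda\supset\pi^R(E\cap\pi^{-1}L)$, and likewise for $\Lambda'$. The reductions of $E$ and $E'$ are distinct planes, so they span the residue space. By Nakayama's lemma,
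\[
\pi^{R-1}L\subset\Lambda+\Lambda'\subset\pi^{-1}L.
\]
Thus $y$ is within distance $R$ of $[\Lambda+\Lambda']$. As the representatives vary, this class takes at most $d(x,x')+1$ values.
\end{proof}

\section{Algebras of kernels}

\subsection{Holomorphically closed subalgebras}
We use the following form of a criterion of Blackadar and Cuntz \cite{BC}.

\begin{lemma}\label{smooth}
Let $\A$ be a dense subalgebra of a $C^*$-algebra $A$. Let $\|\cdot\|=N_0\le N_1\le\dots\le N_s$ be norms on $\A$ such that
\begin{equation}\label{leibniz}
N_i(ab)\le C\big(N_i(a)N_{i-1}(b)+N_{i-1}(a)N_i(b)\big)\qquad(1\le i\le s).
\end{equation}
Let $\D$ be the completion of $\A$ for $N_s$. Then an element of the unitization $\D^+$ is invertible if and only if its image in $A^+$ is invertible. Moreover $\D\to A$ induces an isomorphism in $K$-theory.
\end{lemma}

\begin{proof}
The inequalities extend to $\D$ and give $N_i(a^{2n})\le2CN_i(a^n)N_{i-1}(a^n)$. Hence $\lim N_i(a^n)^{1/n}$ does not depend on $i$.

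Suppose the image of $a\in\D^+$ is invertible. Choose $b\in\D^+$ such that $1-ab$ and $1-ba$ lie in $\D$ and have images of norm less than $1$. They then have spectral radius less than $1$ in $\D$, so $a$ is invertible. The last assertion is the density theorem \cite[Appendix]{Bo}.
\end{proof}

As a first example, let $\ell$ act by multiplication on $\ell^2(\Gamma,B)$. Let $\mathcal C$ be the completion of $B[\Gamma]$ for the norm $\|a\|_{\mathcal C}=\|a\|+\|[\ell,a]\|$. Lemma \ref{smooth} applies to it. Evaluating on the basis vector at the identity gives
\begin{equation}\label{ell2}
\sum_g(1+\ell(g))^2\|a_g\|_2^2\le C\|a\|_{\mathcal C}^2 .
\end{equation}
This is the only decay estimate on the group that we shall use.

\subsection{Kernels on the bundle of conformal structures}\label{realalg}
Let $k=\RR$ and $A=C_0(Z)_\Gamma$. Let $\A$ consist of the finite sums $\sum a_gU_g$ with $a_g$ in the algebraic tensor product of $wC^\infty(\overline Z)$ and $B$.

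Let $\E=\E^0\oplus\E^1\oplus\E^2$ be the algebra of finite sums $\sum x_gU_g$, where the $x_g$ are $B$-valued horizontal forms with coefficients depending on a point of $P$. Define
\[
\delta^i\Big(\sum x_gU_g\Big)=\sum x_g\wedge n_g^i\,U_g .
\]
Then $x\varepsilon^i=\pm\varepsilon^ix+\delta^ix$, so $\delta^i$ is a graded derivation of $\E$. For $a\in\A$ write
\[
da=\sum_i\varepsilon^i\partial_ia+\nabla a,\qquad\partial_ia\in\E^0,\quad\nabla a\in\E^1 .
\]
The Leibniz rule for $d$ shows that each $\partial_i$ is a derivation, and that
\begin{equation}\label{nabla}
\nabla(ab)=(\nabla a)b+a\nabla b+\sum_i(\delta^ia)\,\partial_ib .
\end{equation}

On bounded elements of $\E^0$ we use the norm of $C_b(P)_\Gamma$. On $\E^1$ we put
\[
\|x\|_2^2=\sum_g\int\big(\|x_{g,1}\|_2^2+\|x_{g,2}\|_2^2\big)\,dm,\qquad x_g=x_{g,1}\eta^1+x_{g,2}\eta^2.
\]
The group $\Gamma$ acts unitarily on square integrable horizontal $1$-forms. By Fell's absorption principle, left and right multiplication are therefore regular representations, and $\|axb\|_2\le\|a\|\,\|x\|_2\,\|b\|$. We shall need the weighted norm
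\[
\|x\|_*=\max\big(\|w^{-1/2}xw\|_2,\ \|xw^{1/2}\|_2\big).
\]
Since $w\le1$, we have
\begin{equation}\label{module}
\|xb\|_*\le\|x\|_*\|w^{-1}b\|,\qquad\|bx\|_*\le\|w^{-1}b\|\,\|x\|_*\qquad(x\in\E^1,\ b\in\E^0).
\end{equation}
Define norms on $\A$ by
\begin{align*}
N_1(a)&=\|w^{-1}a\|,& N_2(a)&=N_1(a)+\sum_i\|w^{-1}\partial_ia\|,\\
N_3(a)&=N_2(a)+\sum_i\|\delta^ia\|_*,& N_4(a)&=N_3(a)+\|\nabla a\|_*+\sum_{i,j}\|\delta^i\partial_ja\|_* .
\end{align*}
The coefficients of $a$ and $\partial_ia$ are $O(w)$. Those of $\nabla a$, $\delta^ia$ and $\delta^i\partial_ja$ are $O(w^{1/2})$. By Lemma \ref{key}, all four norms are finite. The derivation rules, \eqref{nabla} and \eqref{module} give \eqref{leibniz}. Let $\D$ be the completion for $N_4$.

\begin{proposition}\label{realconst}
For $a\in\A$ and $b\in B[\Gamma]$ we have $N_4(ab)\le C_a\|b\|_{\mathcal C}$.
\end{proposition}

\begin{proof}
Since $db=0$, we have $\partial_i(ab)=(\partial_ia)b$ and $\nabla(ab)=(\nabla a)b$. This bounds $N_2(ab)$. The remaining terms are sums of elements of two kinds.

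The first kind is $xb$, where $x\in\E^1$ has finitely many coefficients, all $O(w^{1/2})$. Here
\[
\|xb\|_*^2\le C\sum_g\|b_g\|_2^2\;\sup_h\int(w_h^2+w\,w_h)\,dm .
\]
The supremum is finite by Lemma \ref{key} and the Cauchy--Schwarz inequality.

The second kind is $y\,\delta^ib$, where $y\in\E^0$ has finitely many coefficients, all $O(w)$. Then $w^{-1/2}yw^{-1/2}$ and $yw^{-1}$ are bounded, so
\begin{align*}
\|y\,\delta^ib\|_*^2&\le C\big(\|w^{1/2}(\delta^ib)w\|_2^2+\|w(\delta^ib)w^{1/2}\|_2^2\big)\\
&=C\sum_g\|b_g\|_2^2\int(w\,w_g^2+w^2w_g)|n^i_g|^2\,dm .
\end{align*}
Now apply Lemma \ref{key} and \eqref{ell2}.
\end{proof}

\subsection{Kernels near a wall}\label{wallalg}
Let $k$ be non-archimedean, and let $\mathcal H$ be the $\ell^2$-space of the set of all cells of $X$. Let $\J_0$ be the set of operators on $\mathcal H$ which, for some $R$ and some $M\ge n_0$, have the form
\begin{equation}\label{J0}
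T=T_{\rm fin}+\bigoplus_{r_x(y)\le R,\ n_x(y)\ge M}T_y .
\end{equation}
Here $T_{\rm fin}$ is a finite matrix and $T_y$ acts on $\ell^2(C_x(y))$. We require $T_y=T_{y^-}$, under the identification of the two blocks, whenever $n_x(y)>M$.

By (S), two base vertices define the same blocks, parents and identifications at all sufficiently high levels. Hence $\J_0$ is a $*$-algebra that does not depend on $x$, and $G$ acts on it by conjugation. Its norm closure $\J$ contains the compact operators. Put $A=\J_\Gamma$, and let $\A\subset A$ be the algebraic crossed product of $B\otimes\J_0$.

Fix $N$ so that all vertices within distance $2$ of a vertex of level at least $N$ have level at least $n_0$. For $R\ge0$ put
\[
\Sigma=\{y: r_x(y)\le R,\ n_x(y)\ge N\}.
\]
Let $W$ be the union of the blocks $C_x(y)$, $y\in\Sigma$, and of a finite set of further cells. Let $f$ be the projection onto that finite set. The projections $1_W\in\J_0$ form an approximate unit of $A$. We now define norms on the corner $\A_W=1_W\A1_W$.

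Consider the unitary $G$-modules
\[
\mathcal K=\bigoplus_{(y,\Pi)}\ell^2(C(y,\Pi)),\qquad\mathcal K'=\bigoplus_{(y,\Pi,S)}\ell^2(C(y,\Pi)).
\]
Here $y$ runs over all vertices, $\Pi$ over the planes in its residue space, and $S$ over the lines outside $\Pi$. We call the indices \emph{labels}.

Define partial isometries $J:\mathcal H\to\mathcal K$ and $J':\mathcal H\to\mathcal K'$, both with initial projection $1_W-f$. For $y\in\Sigma$, the map $J$ sends the block $C_x(y)$ to the summand labelled $(y,\Pi_x(y))$. The map $J'$ sends it to the summand labelled $(y^-,\Pi_x(y^-),S_y)$.

For $a\in\A_W$, the element $JaJ^*$ lies in the von Neumann crossed product of $B\otimes\mathcal B(\mathcal K)$ by $\Gamma$. This algebra has the semifinite trace $\Tr$ induced by $\tau_B$ and the operator trace, with norms $\|\cdot\|_1$ and $\|\cdot\|_2$. Taking block diagonal parts of the coefficients defines a trace-preserving conditional expectation $E$ on it. Define $E'$ in the same way for $\mathcal K'$.

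Repeating each block for the $q^2$ choices of $S$ gives a $*$-homomorphism $\alpha$ from the range of $E$ to the range of $E'$. It multiplies the trace by $q^2$. Put
\begin{align*}
\Theta(a)&=\alpha E(JaJ^*),& o(a)&=(1-E)(JaJ^*),\\
\Theta'(a)&=E'(J'aJ'^*),& o'(a)&=(1-E')(J'aJ'^*),
\end{align*}
and
\[
N_1(a)=\|a\|+\|o(a)\|_2+\|o'(a)\|_2,\qquad N_2(a)=N_1(a)+\|\Theta(a)-\Theta'(a)\|_1 .
\]
By \eqref{J0} and (S), the coefficients of $o(a)$, $o'(a)$ and $\Theta(a)-\Theta'(a)$ are finite matrices. So these norms are finite.

\begin{proposition}\label{wallconst}
The norms $N_1,N_2$ satisfy \eqref{leibniz} on $\A_W$. Moreover $N_2(1_Wb1_W)\le C\|b\|_{\mathcal C}$ for $b\in B[\Gamma]$.
\end{proposition}

\begin{proof}
The difference $JabJ^*-JaJ^*JbJ^*=JafbJ^*$ has $L^1$- and $L^2$-norms at most $C\|a\|\,\|b\|$. Also, $E$ is the orthogonal projection onto a subalgebra. Hence
\[
\|o(ab)\|_2\le\|o(a)\|_2\|b\|+\|a\|\,\|o(b)\|_2+C\|a\|\,\|b\|,
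\]
and
\[
\Theta(ab)-\Theta(a)\Theta(b)=\alpha E\big(o(a)o(b)+JafbJ^*\big).
\]
The right-hand side has $L^1$-norm at most $CN_1(a)N_1(b)$. The same holds for $o'$ and $\Theta'$. Since
\[
\Theta(a)\Theta(b)-\Theta'(a)\Theta'(b)=(\Theta-\Theta')(a)\,\Theta(b)+\Theta'(a)\,(\Theta-\Theta')(b),
\]
we obtain \eqref{leibniz}.

Now let $a=1_Wb1_W$. The coefficient of $U_g$ in $JaJ^*$ is $b_gJ\,g(J^*)$, where $g(J)$ is the map $J$ constructed from $gx$. A diagonal block of $J\,g(J^*)$ is the identity if its label occurs for both $x$ and $gx$, and is zero otherwise. The same is true for $J'$, because a label determines the child, its block and the identification. Therefore
\[
\Theta(a)=QbQ,\qquad\Theta'(a)=Q'bQ',\qquad\text{with }Q=\alpha(JJ^*),\ Q'=J'J'^* .
\]
The projections $Q$ and $Q'$ differ only in the finitely many labels at level $N-1$. Thus $\|\Theta(a)-\Theta'(a)\|_1\le C\|b\|$.

Finally,
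\[
\|o(a)\|_2^2+\|o'(a)\|_2^2\le2\sum_g\|b_g\|_2^2\,\nu(g),
\]
where $\nu(g)$ counts the cells $\sigma\in C_x(y)\cap C_{gx}(y')$, with $y\in\Sigma$ and $y'\in g\Sigma$, whose labels in $\mathcal K$ or in $\mathcal K'$ differ for $x$ and $gx$.

Let $\sigma$ be such a cell. If $\Pi_x(y')=\Pi_{gx}(y')$, then $\sigma\in C_x(y')$, so $y=y'$ by disjointness of the blocks. The labels can then differ only if $\Pi_x(y^-)\ne\Pi_{gx}(y^-)$. So the two planes differ at $y'$ or at $y^-$, and at that vertex $r_x$ and $r_{gx}$ are bounded in terms of $R$. Lemma \ref{count} gives $\nu(g)\le C(1+\ell(g))$, and \eqref{ell2} completes the proof.
\end{proof}

We denote the completion of $\A_W$ for $N_2$ by $\D_W$.

\section{Difference classes}

\subsection{The resolvent loop}\label{loop}
Let $\varphi,\varphi_0$ be $*$-homomorphisms from $B\rtimes_r\Gamma$ to the multiplier algebra of a $C^*$-algebra $A$, and suppose that $\varphi-\varphi_0$ takes values in $A$. As in \cite{Cu}, they define a homomorphism
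\[
\beta:K_0(B\rtimes_r\Gamma)\to K_0(A),\qquad\beta[p]=[\varphi(p)]-[\varphi_0(p)].
\]
Given a projection $p$, choose a self-adjoint $h\in B[\Gamma]$ with $\|h-p\|<1/4$. The open set $\Omega=\CC\setminus(\spec h\cup\{0\})$ is connected, and contains the circle $|\lambda-1|=1/2$. All contour integrals below are taken over this circle. For $\lambda\in\Omega$ put
\[
H=\varphi(h),\quad H_0=\varphi_0(h),\quad R_1=(\lambda-H)^{-1},\quad R_0=(\lambda-H_0)^{-1},
\]
and $r=\lambda^{-1}h(\lambda-h)^{-1}$. Then $R_1=\lambda^{-1}+\varphi(r)$ and $R_0=\lambda^{-1}+\varphi_0(r)$. By Lemma \ref{smooth}, $r$ is a holomorphic function from $\Omega$ to $\mathcal C$. The element
\begin{equation}\label{u}
u(\lambda)=(\lambda-H)R_0=1-(H-H_0)R_0
\end{equation}
is invertible in $A^+$, and
\begin{equation}\label{logder}
u^{-1}\partial_\lambda u=R_0^{-1}(R_1-R_0)R_0 .
\end{equation}
Deforming $h$ linearly to $p$ shows that the restriction of $u$ to the circle represents $\beta[p]$, under the Bott isomorphism $K_0(A)\cong\pi_1(GL_\infty A)$.

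\subsection{The class of a line bundle}
Let $k=\RR$. Let $V$ be the vertical tangent bundle of $\overline Z$, with the Euclidean metric of the discs. It is the pull-back of $V_0$. The group $G$ acts unitarily on $V$, through the derivative divided by its modulus. The outward unit normal is a $G$-invariant section of $V$ over $\partial\overline Z$.

Choose a smooth isometric embedding $s_0$ of $V_0$ in a trivial bundle, and put
\[
s(v)=\frac{\big(2\langle v,z\rangle,\ w\,s_0(v)\big)}{1+|z|^2}\qquad(v\in V_z).
\]
This is an isometric embedding of $V$ in a trivial bundle. It sends the outward normal to the first basis vector.

Fix $j\ge1$. Let $s_g=(s\circ g^{-1})^{\otimes j}$, which is an embedding of $V^{\otimes j}$, and put $c_{g,g'}=s_gs_{g'}^*$. On $\partial\overline Z$, every $c_{g,g'}$ equals one constant rank one projection $e_\infty$. Define
\[
\varphi(bU_g)=b\,c_{1,g}U_g,\qquad\varphi_0(bU_g)=b\,e_\infty U_g .
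\]
These extend to $*$-homomorphisms of $B\rtimes_r\Gamma$, because they are the tensor products of the regular representation with unitary equivariant bundles. Their difference maps $B[\Gamma]$ into matrices over $\A$. We write $\beta_j$ for the resulting homomorphism.

\begin{proposition}\label{realgamma}
$\beta_j\gamma=\beta_j$.
\end{proposition}

\begin{proof}
The map $\beta_j$ is induced by the class $[V^{\otimes j}]-[1]\in KK^G(\CC,C_0(Z))$, the two bundles being identified on the boundary. The product with $\gamma$ can be moved to the right, where it acts on $C_0(Z)$. Since $Z$ is homogeneous with amenable stabilizers, $(\gamma1)$ applies.
\end{proof}

\subsection{The class of a matching}
Let $k$ be non-archimedean, and write $x=[\Lambda]$. We assign an edge $F_x(\sigma)$ to each vertex $\sigma\ne x$ and to each triangle $\sigma$.
\begin{itemize}
\item For a vertex $[L]$, scale $\Lambda$ so that $\Lambda\subset\pi^{-1}L$ and $\Lambda\not\subset L$. Take the edge joining $[L]$ to $[L+\Lambda]$.
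\item For a triangle $(L_i)_{i\in\ZZ}$, let $j$ be minimal with $\Lambda\subset L_j$. Take the edge opposite to $[L_j]$.
\end{itemize}

\begin{lemma}\label{matching}
The map $F_x$ is a bijection onto the set of edges. It preserves each block $C_x(y)$, compatibly with the identification $C_x(y)\cong C_x(y^-)$. If $r_x$ is large on the vertices of $\sigma$, in terms of $d(x,x')$, then $F_x(\sigma)=F_{x'}(\sigma)$.
\end{lemma}

\begin{proof}
Write an edge as $L\subset L'$, with $L'/L$ of dimension one. Scale $\Lambda$ so that $\Lambda\subset\pi^{-1}L$ and $\Lambda\not\subset L$. The image of $\Lambda$ in $\pi^{-1}L/L'$ has dimension $0$, $1$ or $2$. Accordingly, the unique preimage of the edge is the vertex $[L]$, the triangle $L\subset L'\subset L'+\Lambda$, or the vertex $[L']$.

Next let $\Pi=\Pi_x(y)$. If $\bar x(y)=\Pi$, then $F_x$ sends $\{y\}$ to $\{y,[L_\Pi]\}$, and each triangle $\{y,[L_S],[L_\Pi]\}$ to $\{y,[L_S]\}$. If $\bar x(y)$ is a line $S_0$, the rule is the same, except that the images of the vertex and of the triangle with $S=S_0$ are exchanged. This proves the second assertion.

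The last assertion follows from (S). For a triangle, note that $\bar x([L_{j-1}])$ is the line $L_j/L_{j-1}$, so the same holds for $x'$.
\end{proof}

Let $e_+$ and $e_-$ be the projections of $\mathcal H$ onto the cells of even and of odd dimension. Regard $F_x$ as an operator on $\mathcal H$ which fixes the basis vector of $x$ and vanishes on edges. Then
\[
F_x^*F_x=e_+,\qquad F_xF_x^*=e_-+1_{\{x\}} .
\]
By Lemma \ref{matching}, $e_\pm$ and $F_x$ are multipliers of $\J_0$, and $F_x-F_{x'}\in\J_0$ for every $x'$. Define
\[
\varphi(bU_g)=F_x\,bU_g\,F_x^*=b\,F_xF_{gx}^*U_g,\qquad\varphi_0(bU_g)=b\,e_-U_g .
\]
The difference maps $B[\Gamma]$ into $\A$. We write $\beta$ for the resulting homomorphism.

\begin{proposition}\label{wallgamma}
$\beta\gamma=\beta$.
\end{proposition}

\begin{proof}
The map $\beta$ is induced by the Kasparov module $(e_+\J\oplus e_-\J,\ e_-F_x)$ for $(\CC,\J)$. Let $C(\overline X)$ act on $\mathcal H$ by evaluation at barycentres. This action commutes with $F_x$ modulo compact operators, because $F_x$ moves cells by a bounded distance.

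We claim that $C(\overline X)$ also acts by multipliers of $\J$. The ancestors of a vertex with $r_x\le R$ are the classes of $\langle\pi^{-i}e_1,\pi^{-i}e_2,e_3\rangle$. They lie on a geodesic segment which ends at bounded distance from $x$. So the descendants of such a vertex form a set whose diameter in $\overline X$ tends to zero, uniformly, as its level grows. A continuous function is therefore nearly constant on each of these sets, which proves the claim.

The module thus defines a class in $KK^\Gamma(C(\overline X),\J)$. Hence $\beta$ factors through the inclusion $\CC\to C(\overline X)$, and Lemma \ref{boundary} applies.
\end{proof}

\section{Cyclic cocycles and pairings with $K$-theory}

\subsection{The transverse fundamental class}
Let $k=\RR$. For a finite sum $\omega=\sum\omega_gU_g$ of $B$-valued smooth forms on $\overline Z$, put $\int\omega=\int_{\overline Z}\tau_B(\omega_1)$. This is a graded trace. By Stokes' theorem,
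\[
\Phi(a_0,\dots,a_4)=\int a_0\,da_1\,da_2\,da_3\,da_4
\]
is a cyclic cocycle on $\A$.

\begin{proposition}\label{extension}
$\Phi$ extends continuously to $\D$.
\end{proposition}

\begin{proof}
For $x\in\E^2$ let $T(x)$ be the integral of $\varepsilon^1\varepsilon^2\tau_B(x_1)$, averaged over the fibres of $P\to Z$. This is a graded trace, and $|T(xx')|\le\|x\|_2\|x'\|_2$ for $x,x'\in\E^1$. It vanishes on the image of $\delta^i$, because $n^i_1=0$. All the integrands below are $O(w^4)$, so they are integrable.

Expand each $da_l$, and move the two forms $\varepsilon^i$ to the left. This writes $\Phi(a_0,\dots,a_4)$ as a finite sum of terms $\pm T(y_0y_1y_2y_3y_4)$ of total degree two. Each $y_l$ is obtained from $a_l$, $\partial_ia_l$ or $\nabla a_l$ by applying some of the $\delta^i$.

A factor of degree two has the form $\delta^iy$. Since $T\circ\delta^i=0$, we can move this $\delta^i$ to the other factors. So we may assume that two factors $x,x'$ are of the form $\nabla a$, $\delta^ia$ or $\delta^i\partial_ja$, and that the other three are of the form $a$ or $\partial_ia$.

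After a cyclic permutation the term is $T(xbx'b')$, where $b$ and $b'$ are products of factors of degree zero and the product $b'$ is not empty. If $b$ is not empty, the term is bounded by
\[
\|xw\|_2\,\|w^{-1}b\|\,\|x'w\|_2\,\|w^{-1}b'\|.
\]
If $b$ is empty, it is bounded by $\|xw^{1/2}\|_2\,\|w^{-1/2}x'w\|_2\,\|w^{-1}b'\|$. In both cases the bound is at most $\prod_lN_4(a_l)$.
\end{proof}

Let $\varphi$ be the homomorphism associated with $V^{\otimes j}$. For $a_l\in B[\Gamma]$ put
\[
\Psi_j(a_0,\dots,a_4)=\int\varphi(a_0)\,d\varphi(a_1)\cdots d\varphi(a_4).
\]

\begin{proposition}\label{exact}
Let $(m_1,m_2,m_3)=(3,-\frac34,\frac19)$. There is a constant $\kappa\ne0$ such that
\[
\sum_{j=1}^3m_j\,\Psi_j(a_0,\dots,a_4)=\kappa\,\tau(a_0a_1a_2a_3a_4).
\]
\end{proposition}

\begin{proof}
Take $a_l=b_lU_{g_l}$. Both sides vanish unless $g_0\cdots g_4=1$. In that case put $y_0=1$ and $y_{l+1}=y_lg_l$. Then $\Psi_j(a_0,\dots,a_4)$ equals $\tau(a_0\cdots a_4)$ times
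\begin{equation}\label{psi}
\int_{\overline Z}\tr\big(c_{y_0,y_1}\,dc_{y_1,y_2}\,dc_{y_2,y_3}\,dc_{y_3,y_4}\,dc_{y_4,y_0}\big).
\end{equation}

In a local unitary frame of $V$, each $s_y$ is a unit vector. Let $\theta_y$ be the form $s_y^*ds_y$ for $j=1$. For general $j$ we then have
\[
s_y^*ds_y=j\theta_y,\qquad ds_y^*\,s_y=-j\theta_y,\qquad ds_y^*\wedge ds_y=j\,d\theta_y .
\]
Expand the integrand of \eqref{psi} by the Leibniz rule. Each term is a product of two, three or four such factors. There is exactly one term with two factors, namely $j^2d\theta_{y_2}\wedge d\theta_{y_4}$.

So \eqref{psi} is a linear combination of $j^2$, $j^3$ and $j^4$, with coefficients independent of $j$. The numbers $m_j$ satisfy
\[
\sum m_jj^2=1,\qquad\sum m_jj^3=\sum m_jj^4=0.
\]
The weighted sum of the integrals \eqref{psi} is therefore $\int d\theta_{y_2}\wedge d\theta_{y_4}$.

Each $\theta_y$ is a connection on $V$ for which the outward normal is parallel along $\partial\overline Z$. By Stokes' theorem the last integral is a constant $\kappa$, independent of $y_2$ and $y_4$. It equals $(2\pi i)^2$ times the square of the first Chern class of $V$ relative to the boundary.

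The section $z$ extends the outward normal, and vanishes transversally along the zero section. So this square is the self-intersection number of the zero section, which is $\pm4$.
\end{proof}

\subsection{The finite-part trace}
Let $k$ be non-archimedean. For $T$ as in \eqref{J0} define
\[
\FP(T)=\Tr(T_{\rm fin})+\frac1{1-q^2}\sum_{n_x(y)=M}\tr(T_y).
\]
In other words, the blocks of $T$ form finitely many trees with $q^2$ children at each vertex, and we sum each geometric series formally.

The identity $\frac1{1-q^2}=1+\frac{q^2}{1-q^2}$ shows that the value does not change when the root of one tree is moved into $T_{\rm fin}$. Hence $\FP$ depends neither on $M$ nor, by (S), on $x$. In particular it is $G$-invariant. It is a trace, because any two elements of $\J_0$ are simultaneously block diagonal outside a finite set of cells which both preserve.

So $\FP$ and $\tau_B$ induce a trace on $\A$, again denoted $\FP$. Since $F_xF_x^*-e_-=1_{\{x\}}$, we have
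\begin{equation}\label{wallexact}
\FP\big(\varphi(a)-\varphi_0(a)\big)=\tau(a)\qquad(a\in B[\Gamma]).
\end{equation}

\begin{proposition}\label{wallextension}
$\FP$ extends to a continuous trace on $\D_W$.
\end{proposition}

\begin{proof}
We claim that for $a\in\A_W$,
\[
\FP(a)=\Tr(af)+\frac1{q^2-1}\Tr\big(\Theta(a)-\Theta'(a)\big).
\]
Only the coefficient of $U_1$ contributes to either side. Let $s_n$ be the sum of the traces of its diagonal blocks at level $n$, and put $S_n=s_N+\dots+s_n$.

Summing over the labels whose vertex has level at most $n$ gives, for large $n$,
\[
\Tr(\Theta(a)-\Theta'(a))=q^2S_n-S_{n+1}=(q^2-1)S_n-s_{n+1}.
\]
This proves the claim, and the right-hand side of the claim is bounded by $CN_2(a)$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
We use the notation of \S\ref{loop}.

\smallskip
\emph{The real case.} For a smooth loop $v$ of invertible matrices over $\D^+$, put
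\[
\langle\Phi,v\rangle=\frac1{2\pi i}\oint\Phi(v^{-1}\partial_\lambda v,\,v^{-1},\,v,\,v^{-1},\,v)\,d\lambda ,
\]
where $\Phi$ is extended by zero whenever an argument is $1$. Up to a constant, this is the pairing of $K_1(C^\infty(S^1,\D))$ with the product of $\Phi$ and the fundamental class of the circle \cite{C1}. It is therefore additive and homotopy invariant. By Lemma \ref{smooth} and Proposition \ref{extension}, it defines a homomorphism on $K_0(A)$.

Fix $j$, and let $u$ be given by \eqref{u}. We have $H-H_0\in\A$, so Proposition \ref{realconst} shows that $u$ is a holomorphic function from $\Omega$ to $\D^+$. By Lemma \ref{smooth} its values are invertible there. Hence
\[
I_j(\lambda)=\Phi(u^{-1}\partial_\lambda u,\,u^{-1},\,u,\,u^{-1},\,u)
\]
is holomorphic on $\Omega$.

Near $\infty$, the Laurent coefficients of $u^{\pm1}$ lie in $\A^+$. So we can compute $I_j$ there with formal power series in $\lambda^{-1}$, whose coefficients are finite sums of smooth forms. Since $dR_0=0$, we have
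\[
u^{-1}du=-R_0^{-1}(R_1\,dH)R_0,\qquad(R_1\,dH)^2=dR_1\,dH .
\]
Together with \eqref{logder} and the trace property, this gives
\[
I_j=\int u^{-1}\partial_\lambda u\,(u^{-1}du)^4=\int\big(\varphi(r)-\varphi_0(r)\big)\,dR_1\,dH\,dR_1\,dH .
\]
The term containing $\varphi_0(r)$ vanishes by Stokes' theorem, because $d\varphi_0(r)=0$ and $H$ is constant on the boundary. Thus $I_j=\Psi_j(r,r,h,r,h)$. By Proposition \ref{exact},
\[
\sum_jm_jI_j(\lambda)=\kappa\,\tau(r^3h^2)=\kappa\,\lambda^{-3}\,\tau\big(h^5(\lambda-h)^{-3}\big)
\]
near $\infty$. Both sides are holomorphic on the connected set $\Omega$, so the identity holds on all of $\Omega$.

For $s\in\spec h$, the integral $\frac1{2\pi i}\oint\lambda^{-3}s^5(\lambda-s)^{-3}d\lambda$ equals $6$ if $s$ is inside the circle, and $0$ otherwise. The spectral projection of $h$ for the inside of the circle is equivalent to $p$. Therefore
\[
\sum_jm_j\,\langle\Phi,\beta_j[p]\rangle=6\kappa\,\tau(p).
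\]
Since $\kappa\neq0$, Proposition \ref{realgamma} now gives $\tau\gamma=\tau$.

\smallskip
\emph{The non-archimedean case.} Take $W$ so large that $H-H_0\in\A_W$. With respect to the projection $1_W$, the element $u$ is triangular, with diagonal entries $1$ and
\[
u_W=1_W-(H-H_0)\,1_WR_01_W .
\]
So $u_W$ is invertible in $1_WA1_W$, and its restriction to the circle also represents $\beta[p]$. By Proposition \ref{wallconst} and Lemma \ref{smooth}, $u_W$ is a holomorphic function from $\Omega$ to the invertible elements of $\D_W$. By Proposition \ref{wallextension},
\[
I(\lambda)=\FP(u_W^{-1}\partial_\lambda u_W)
\]
is holomorphic on $\Omega$.

Near $\infty$ we again compute with formal power series, now with coefficients in $\A$. The trace property gives $I=\FP(u^{-1}\partial_\lambda u)$. By \eqref{logder} and \eqref{wallexact},
\[
I(\lambda)=\FP(R_1-R_0)=\tau(r).
\]
This identity continues to all of $\Omega$, and hence
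\begin{equation}\label{period}
\frac1{2\pi i}\oint\FP(u_W^{-1}\partial_\lambda u_W)\,d\lambda=\tau(p).
\end{equation}
Since $\FP$ is a continuous trace on $\D_W$, the left-hand side depends only on the class of the loop in $K_0(\D_W)=K_0(1_WA1_W)$.

Suppose that $\beta[p]=\beta[p']$. The group $K_0(A)$ is the direct limit of the groups $K_0(1_WA1_W)$, so the two loops have the same class in some corner. By \eqref{period}, $\tau(p)=\tau(p')$. Thus $\tau$ vanishes on the kernel of $\beta$. By Proposition \ref{wallgamma}, this kernel contains the range of $1-\gamma$. \qed

\section{Traces of projections and geometric applications}\label{appl}

\subsection{Proof of Theorem \ref{main}}
The group $K_0(B\rtimes_r\Gamma)$ is the direct limit of the corresponding groups for the finitely generated subgroups of $\Gamma$, compatibly with $\tau$ and $\mu$. We may therefore assume that $\Gamma$ is finitely generated.

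Then $\Gamma\subset GL_3(\mathcal O_S)$ for a finite non-empty set $S=\{v_1,\dots,v_s\}$ of places containing the archimedean ones. So $\Gamma$ is discrete in $\prod_{v\in S}GL_3(F_v)$. Each $F_v$ is $\RR$ or non-archimedean. Applying Theorem \ref{local} once for each place gives
\[
\tau(x)=\tau(\gamma_{v_1}\cdots\gamma_{v_s}x)\qquad\text{for all }x\in K_0(B\rtimes_r\Gamma).
\]
By $(\gamma2)$, the class on the right is in the range of $\mu$. This proves $(i)$.

L\"uck \cite[Theorem 0.3]{Lu} showed that, for $B=\CC$, the trace of every class in the range of $\mu$ lies in the ring described in $(ii)$. So $(ii)$ follows from $(i)$.

If $\Gamma$ is torsion-free, that ring is $\ZZ$. A projection in $C^*_r\Gamma$ then has trace $0$ or $1$. Since $\tau$ is faithful, the projection is $0$ or $1$. Every idempotent is similar to a projection, which proves $(iii)$. \qed

\subsection{Index formulae and spectra}
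The first consequence is that, for these groups, formula \eqref{L2} accounts for every value of the trace.

\begin{corollary}
Let $\Gamma$ be as in Theorem \ref{main}, and let $x\in K_0(C^*_r\Gamma)$. There are a proper cocompact $\Gamma$-manifold $M$ with an equivariant spin$^c$ structure, and a twisted Dirac operator on $M$, such that
\[
\tau(x)=\int_M\chi_M\,{\rm AS}(M).
\]
\end{corollary}

\begin{proof}
By Theorem \ref{main}$(i)$, $\tau(x)=\tau(\mu(y))$ for some $y\in K_0^{\rm top}(\Gamma;\CC)$. By \cite{BHS}, $y$ is represented by a twisted Dirac operator on such a manifold. Now apply \eqref{L2}.
\end{proof}

\begin{corollary}
Let $\Gamma$ be as in Theorem \ref{main} and torsion-free. The spectrum of a self-adjoint element of $M_n(C^*_r\Gamma)$ has at most $n$ connected components. In particular, if $\Gamma$ is finitely generated, the spectrum of the Laplacian of any of its Cayley graphs is an interval.
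\end{corollary}

\begin{proof}
A partition of the spectrum into $n+1$ non-empty closed sets would give $n+1$ non-zero orthogonal projections. Their traces would be positive integers with sum $n$, which is impossible.
\end{proof}

\end{document}
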